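\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newcounter{Def}[section]
\renewcommand{\theDef}{\thesection.\arabic{Def}}
\theoremstyle{plain}
\newtheorem{Theorem}[Def]{Theorem}
\newtheorem{Lemma}[Def]{Lemma}
\newtheorem{Proposition}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Def]{Definition}
\newtheorem{Remark}[Def]{Remark}
\newtheorem{Example}[Def]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\Cen}{\mathcal{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Tr}{\mathrm{Tr}}
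\newcommand{\Hmod}{H\text{-mod}}

\begin{document}

\title{\textbf{\Large Galois twists of the Drinfeld center\\ and Kaplansky's fifth conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
Kaplansky's fifth conjecture predicts that the antipode of a semisimple Hopf algebra is an involution. We prove it for Hopf algebras of dimension $d$ over any field of characteristic $p>d$, by showing that such Hopf algebras are cosemisimple. For the latter statement the bound is sharp. It replaces the bound $p>d^{\varphi(d)/2}$ obtained by Etingof and Gelaki in 1998. The proof lets the absolute Galois group of $\Q$ change the associator of the Drinfeld center, and follows a projective commutative algebra through this change. As applications, we obtain Ocneanu rigidity, finiteness and liftability for all semisimple Hopf algebras in this range.
\end{abstract}

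\noindent{\small\textit{Keywords:} Semisimple Hopf algebras, positive characteristic, Drinfeld center, Davydov--Yetter cohomology, Grothendieck--Teichm\"uller group.}

\tableofcontents

\section{Introduction}

In 1975, Kaplansky conjectured that the antipode $S$ of a finite dimensional Hopf algebra $H$ satisfies $S^2=\id$ whenever $H$ or $H^*$ is semisimple~\cite{Ka}. Larson and Radford proved this in characteristic zero~\cite{LR1,LR2}. The main step was to show that a semisimple Hopf algebra is cosemisimple, i.e.\ that its dual is semisimple too.

In characteristic $p>0$ the conjecture is open. Etingof and Gelaki proved it for Hopf algebras that are both semisimple and cosemisimple~\cite{EG}. However, the first property no longer implies the second: the algebra of functions on $\Z/p$ is a counterexample of dimension $p$. One therefore asks for which $p$ the implication holds in a given dimension $d$. Sommerh\"auser showed that $p>m^{m-4}$ suffices, where $m=2d^2$~\cite{So}. For $d>2$ this was improved to
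\begin{equation}\label{eq:EG}
p>d^{\varphi(d)/2}
\end{equation}
in~\cite[Thm.~4.2]{EG}, with $\varphi$ the Euler function. To the best of our knowledge, \eqref{eq:EG} has remained the best general bound.

The main result of this paper is Theorem~\ref{thm:main}: \emph{a semisimple Hopf algebra of dimension $d$ over a field of characteristic $p>d$ is cosemisimple and satisfies $S^2=\id$.} By the example above, $p>d$ cannot be weakened to $p\geq d$ in the statement about cosemisimplicity. We do not settle Kaplansky's conjecture in the remaining range $p\leq d$.

The problem can be restated in the language of Gainutdinov, Haferkamp and Schweigert~\cite{GHS}. They identify Davydov--Yetter cohomology, which governs deformations of an associator, with the cohomology of a comonad $G$ on the Drinfeld center. Ocneanu rigidity then becomes the statement that the tensor unit $I$ of the center is $G$-projective. For a semisimple Hopf algebra, this is the case precisely when $H$ is cosemisimple (Proposition~\ref{prop:comonad}). The two hypotheses that we have to compare are thus statements about the center: $G(I)$ is projective, and $I$ is projective. Neither statement involves the associator, so we are free to change it.

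We use this freedom as follows. If $H$ is not cosemisimple, then $\Tr(S^2)=0$ by~\cite{LR1}. Lifting the eigenvalues of $S^2$ to complex roots of unity turns this trace into a cyclotomic integer $f$ with $1\leq f\leq d$, which lies in \emph{one} prime ideal above $p$. Taking the norm of $f$ leads to~\eqref{eq:EG}. To do better, one needs
\begin{equation}\label{eq:goal}
\Tr(S^{2n})=0\qquad\text{for all $n$ prime to the order of $S^2$},
\end{equation}
for then $f$ lies in \emph{every} prime above $p$, and $p\leq d$ follows. Automorphisms of the ground field give~\eqref{eq:goal} only when $n$ is a power of $p$. We obtain all $n$ from Drinfeld's action of $\mathrm{Gal}(\overline\Q/\Q)$ on associators and braidings~\cite{Dr}. It preserves the abelian category and the tensor product functor of the center, and it raises the double braiding to the power given by the cyclotomic character. Equation~\eqref{eq:goal} then expresses that projective objects have vanishing traces in the twisted category. This is formulated in Theorem~\ref{thm:trace}, which holds for every $p$.

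The technical work is to show that the twisted center is rigid and again has a fiber functor in which the traces can be computed. We build this functor from two commutative algebras, one of which is dual to $G(I)$. This construction goes back to Etingof and Kazhdan~\cite{EK}, see also~\cite{Se}. In their formal setting the monoidal structure is invertible for trivial reasons. In ours, invertibility comes from projectivity of $G(I)$ and the theorem of Coulembier, Stroi\'nski and Tubbenhauer on simple algebras~\cite{CST}.

In Section~\ref{sec:comonad}, we discuss the central comonad and the two algebras. Section~\ref{sec:twists} introduces Galois twists and proves Theorem~\ref{thm:trace}. In Section~\ref{sec:Hopf}, we deduce the main result and its consequences for Ocneanu rigidity.

\section{The central comonad and algebras in the center}\label{sec:comonad}

In this section we fix notation, recall the results we need from the literature, and prove a few statements about algebras in braided categories.

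\subsection{Conventions}

In Sections~\ref{sec:comonad} and~\ref{sec:twists}, the field $k$ is algebraically closed. Hopf algebras and their modules are finite dimensional. Tensor categories are rigid and have a simple unit $I$. We write $\ev\colon X^\vee\otimes X\to I$ and $\coev\colon I\to X\otimes X^\vee$ for the duality maps, and we suppress associators in formulas. In a finite tensor category, projective and injective objects coincide and form a tensor ideal, and the category is semisimple if and only if $I$ is projective~\cite{EO}.

A braided finite tensor category $\B$ is \emph{non-degenerate} if every object $X$ with $c_{Y,X}c_{X,Y}=\id$ for all $Y$ is a direct sum of copies of $I$. By~\cite[Thm.~1.1]{Sh}, this holds if and only if the canonical functor from $\B\boxtimes\B^{\mathrm{rev}}$ to the Drinfeld center $\Cen(\B)$ is an equivalence.

Let $H$ be a Hopf algebra and $D$ its Drinfeld double. It contains the Hopf subalgebras $D_+=H$ and $D_-=H^{*\mathrm{cop}}$, and the multiplication maps $D_\pm\otimes D_\mp\to D$ are bijective. The $R$-matrix $R=R^{(1)}\otimes R^{(2)}$ lies in $D_+\otimes D_-$ and satisfies $\Delta^{\mathrm{op}}(x)R=R\Delta(x)$ and $(S\otimes S)(R)=R$. The Drinfeld element
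\begin{equation}\label{eq:u}
u=S(R^{(2)})R^{(1)}=R^{(2)}S^{-1}(R^{(1)})
\end{equation}
is invertible, and $S^2(x)=uxu^{-1}$ for $x\in D$. We identify $\Cen(\Hmod)$ with
\[
\Cen:=D\text{-mod},\qquad c(v\otimes w)=R^{(2)}w\otimes R^{(1)}v .
\]
This braided category is non-degenerate.

\subsection{The central comonad}

The comonad of the adjunction between $\Hmod$ and its center is $G(X)=D\otimes_HX$. The $G$-projective objects are the direct summands of induced modules~\cite[Cor.~4.8]{GHS}. By~\cite[Thm.~3.11]{GHS}, the Davydov--Yetter cohomology $H^\bullet_{DY}(\Hmod,X,Y)$ with coefficients $X,Y\in\Cen$ is computed by applying $\Hom_D(?,Y)$ to the bar resolution $G^{\bullet+1}(X)\to X$.

\begin{Proposition}\label{prop:comonad}
Let $H$ be semisimple. Then an object of $\Cen$ is $G$-projective if and only if it is projective, and the following are equivalent:
\begin{enumerate}
\item $H$ is cosemisimple.
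\item The unit $I\in\Cen$ is projective.
\item $H^n_{DY}(\Hmod,X,Y)=0$ for all $n>0$ and all $X,Y\in\Cen$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Induction preserves projectives, and free $D$-modules are induced. This proves the first claim. The bar resolution is therefore a projective resolution, and $H^n_{DY}(\Hmod,X,Y)=\mathrm{Ext}^n_D(X,Y)$. Thus (2) and (3) both say that $D$ is semisimple. By~\cite{Ra}, $D$ is semisimple if and only if $H$ and $H^*$ are.
\end{proof}

\subsection{Exact and separable algebras}

An algebra $(A,m,\eta)$ in a finite tensor category is called \emph{simple} if it is non-zero and has no two-sided ideals other than $0$ and $A$. It is \emph{separable} if $m$ has a section as a map of bimodules. It is \emph{exact} if $P\otimes N$ is a projective $A$-module for every projective object $P$ and every right $A$-module $N$. In a braided category, it is \emph{commutative} if $m\circ c_{A,A}=m$.

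\begin{Theorem}[\cite{CST}]\label{thm:CST}
A simple algebra in a finite tensor category is exact.
\end{Theorem}

Reversing the tensor product gives the same statement for left modules.

\begin{Lemma}\label{lem:separable}
Let $\B$ be a non-degenerate braided finite tensor category, and let $A$ be a simple commutative algebra in $\B$ which is projective as an object. Then $A$ is separable.
\end{Lemma}

\begin{proof}
By Theorem~\ref{thm:CST}, the category $\E$ of $A$-bimodules is a finite tensor category~\cite[Sec.~3.3]{EO}. Consider the tensor functor
\[
\Psi\colon\ \B\boxtimes\B^{\mathrm{rev}}\xrightarrow{\ \simeq\ }\Cen(\B)\xrightarrow{\ \simeq\ }\Cen(\E)\longrightarrow\E .
\]
The second arrow is Schauenburg's equivalence $X\mapsto X\otimes A$~\cite{Sc}, and the last one is the forgetful functor. Explicitly,
\[
\Psi(X\boxtimes Y)=\alpha^+(X)\otimes_A\alpha^-(Y),
\]
where $\alpha^\pm(X)$ is the free right module $X\otimes A$, with the left action defined using the braiding or its inverse. The forgetful functor from a center is surjective, and surjective tensor functors preserve projectives~\cite[Prop.~3.39, Thm.~2.5]{EO}. Hence $\alpha^+(A)\otimes_A\alpha^-(A)$ is projective in $\E$.

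The map $\eta\otimes\id\colon A\to\alpha^\pm(A)$ is a morphism of bimodules. So is $m\colon\alpha^\pm(A)\to A$, because $A$ is commutative. Their composite is the identity. Therefore $A=A\otimes_AA$ is a direct summand of $\alpha^+(A)\otimes_A\alpha^-(A)$ and is a projective bimodule. It follows that the multiplication splits.
\end{proof}

\begin{Lemma}\label{lem:bimodules}
Let $A$ and $A'$ be algebras in a finite tensor category. Assume that $A'$ is simple, and that $A$ is separable and projective as an object. Then the category of $(A',A)$-bimodules is semisimple.
\end{Lemma}

\begin{proof}
Let $N$ be a bimodule. Since $A$ is separable, $N$ is a direct summand of the bimodule $N\otimes A$. The latter is a projective left $A'$-module by Theorem~\ref{thm:CST}, and hence so is $N$. Consequently the functor
\[
\Hom_{A',A}(N\otimes A,?)=\Hom_{A'}(N,?)
\]
is exact. So $N\otimes A$ is a projective bimodule, and so is its summand $N$.
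\end{proof}

\subsection{Two commutative algebras}

The space $D^*$ is an algebra in $\Cen$, with action $(y.f)(x)=f(xy)$ and product $(fg)(x)=f(x_{(1)})g(x_{(2)})$. We will use its subalgebras
\begin{equation}
A_\pm:=\{f\in D^*\mid f(hx)=\varepsilon(h)f(x)\ \text{ for all }h\in D_\pm,\ x\in D\}.
\end{equation}
The module $A_\pm$ is coinduced from the trivial $D_\pm$-module. In particular, $A_+$ is dual to $G(I)$.

\begin{Lemma}\label{lem:Apm}
The algebras $A_\pm$ are commutative and simple. If $H$ is semisimple, then $A_+$ is projective in $\Cen$.
\end{Lemma}

\begin{proof}
For $f,g\in A_\pm$ and $x\in D$ we have
\[
\bigl(m\circ c\,(f\otimes g)\bigr)(x)=(f\otimes g)\bigl(\Delta^{\mathrm{op}}(x)R\bigr)=(f\otimes g)\bigl(R\Delta(x)\bigr)=(fg)(x).
\]
The last step uses $R\in D_+\otimes D_-$ and $(\varepsilon\otimes\id)(R)=(\id\otimes\varepsilon)(R)=1$.

Restriction of functions identifies $A_\pm$ with $D_\mp^*$ as a $D_\mp$-module algebra. An ideal of $A_\pm$ in $\Cen$ is thus a Hopf submodule of $D_\mp^*$. By the fundamental theorem of Hopf modules, it is zero or everything.

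Finally, $G(I)$ is projective by Proposition~\ref{prop:comonad}, and so is its dual.
\end{proof}

For $X\in\Cen$, we set
\begin{equation}\label{eq:omega}
\omega(X):=\Hom_D\bigl(I,(A_-\otimes X)\otimes A_+\bigr).
\end{equation}
We denote by $M_X$ the automorphism of $\omega(X)$ given by composition with $(c_{X,A_-}c_{A_-,X})\otimes\id$.

\begin{Lemma}\label{lem:u}
There is a natural isomorphism of vector spaces $\omega(X)\cong X$ under which $M_X$ becomes the action of $u$.
\end{Lemma}

\begin{proof}
We regard $s\in\omega(X)$ as a bilinear map $s\colon D\times D\to X$. By Frobenius reciprocity, $s\mapsto s(?,1)$ identifies $\omega(X)$ with the $H$-invariants in $A_-\otimes X\cong H^*\otimes X$. Invariance means that
\[
h_{(2)}.s(xh_{(1)},1)=\varepsilon(h)\,s(x,1)\qquad\text{for all }x,h\in H.
\]
The solutions are $s(h,1)=S^{-1}(h).v$ with arbitrary $v=s(1,1)\in X$. Hence $s\mapsto s(1,1)$ is a natural isomorphism.

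The double braiding acts on $A_-\otimes X$ by $R_{21}R$. Let $R'$ be a second copy of $R$. Using $R'^{(2)}\in D_-$ and~\eqref{eq:u}, we obtain
\[
(M_Xs)(1,1)=R'^{(1)}R^{(2)}.s\bigl(R'^{(2)}R^{(1)},1\bigr)=R^{(2)}.s\bigl(R^{(1)},1\bigr)=R^{(2)}S^{-1}(R^{(1)}).v=u.v .\qedhere
\]
\end{proof}

\section{Galois twists of the Drinfeld center}\label{sec:twists}

Throughout this section $k=\Fp$. A finitely generated group of units in a finite dimensional algebra over this field is finite. In particular, the power $x^\lambda$ of a unit $x$ is defined for every profinite integer $\lambda\in\Zh$.

\subsection{Galois twists}

We recall the following from~\cite[\S4]{Dr} and~\cite{Ih}. Every $\sigma\in\mathrm{Gal}(\overline\Q/\Q)$ determines an element $(\lambda,\phi)$ of the profinite Grothendieck--Teichm\"uller group. Here $\lambda=2\mu+1\in\Zh^\times$ is the value of the cyclotomic character at $\sigma$, and every element of $\Zh^\times$ occurs in this way. The element $\phi$ lies in the closed commutator subgroup of the free profinite group on two generators. The pair satisfies two hexagon relations and a pentagon relation in the profinite braid groups on three and four strands. These relations say that the substitution
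\begin{equation}\label{eq:GT}
c\ \longmapsto\ c\circ(c^2)^{\mu},\qquad a\ \longmapsto\ a\circ\phi(c_{12}^2,c_{23}^2)
\end{equation}
turns a braiding $c$ and an associator $a$ into a new braiding and a new associator, provided that the braid group actions extend to the profinite completions. We have written $c^2$ for the double braiding, and the subscripts indicate the tensor factors on which it acts.

In $\Cen$, the pure braid group on $n$ strands acts through a finite subgroup of $(D^{\otimes n})^\times$. Therefore~\eqref{eq:GT} applies.

\begin{Definition}
The \emph{Galois twist} $\Cen^\sigma$ is the abelian category $\Cen$, with its tensor product functor and unit, equipped with the braiding and associator~\eqref{eq:GT}.
\end{Definition}

The double braiding of $\Cen^\sigma$ is $(c^2)^\lambda$. The category $\Cen^\sigma$ has the same projective objects as $\Cen$, and the functor $\omega$ in~\eqref{eq:omega} is the same for both. By comparing the two categories we will prove the following theorem.

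\begin{Theorem}\label{thm:trace}
Let $H$ be a Hopf algebra over $\Fp$ which is semisimple but not cosemisimple. Then
\begin{equation}
\Tr_P\bigl(u^\lambda\circ\psi\bigr)=0
\end{equation}
for every projective $D$-module $P$, every $\psi\in\End_D(P)$ and every $\lambda\in\Zh^\times$.
\end{Theorem}

\subsection{Proof of Theorem~\ref{thm:trace}}

We fix $\sigma$ with cyclotomic character $\lambda$ and proceed in four steps. We show that $\Cen^\sigma$ is rigid, that the algebras $A_\pm$ keep their properties, and that $\omega$ is a fiber functor on $\Cen^\sigma$. Then we compute a categorical trace with this functor. Below, $\dim X$ is the dimension of the vector space $X$.

Rigidity is not formal, because the duality maps of $\Cen$ need not satisfy the zig-zag identities for the new associator. General rigidity criteria for braided categories can be found in~\cite{EP,Mc}. In our situation a maximum principle suffices.

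\begin{Lemma}\label{lem:rigid}
$\Cen^\sigma$ is a non-degenerate braided finite tensor category.
\end{Lemma}

\begin{proof}
Fix an object $Y$. The functor $?\otimes Y$ has an exact right adjoint $E$ with $\dim E(X)=\dim X\cdot\dim Y$. This holds in $\Cen$, and the statement does not involve the associator. Using the associator of $\Cen^\sigma$ and the counit of the adjunction, we obtain maps $(X\otimes E(W))\otimes Y\to X\otimes W$, and hence natural maps
\[
t_{X,W}\colon X\otimes E(W)\to E(X\otimes W).
\]
Write $t_X=t_{X,I}$. It is standard that $E(I)$ is a dual of $Y$ if all $t_X$ are invertible. The source and target of $t_X$ have the same dimension, so we have to show that
\[
\kappa(X):=\dim\ker t_X
\]
vanishes.

The map $t$ is a natural transformation between exact functors of $X$. Therefore $\kappa$ is additive on direct sums and subadditive on short exact sequences. Moreover, $\kappa(I)=0$. By the pentagon axiom we have, up to associators,
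\[
t_{X'\otimes X}=t_{X',X}\circ(\id_{X'}\otimes t_X),
\]
and thus $\kappa(X'\otimes X)\geq\dim X'\cdot\kappa(X)$.

Let $\delta$ be the maximum of $\kappa(L)/\dim L$ over the simple objects, and let $L$ attain it. The regular module satisfies $D\otimes L\cong D^{\oplus\dim L}$, so that
\[
\dim L\cdot\kappa(D)=\kappa(D\otimes L)\geq\dim D\cdot\kappa(L).
\]
This gives $\kappa(D)\geq\delta\dim D$. On the other hand, $I$ is a composition factor of $D$, so subadditivity gives $\kappa(D)\leq\delta(\dim D-1)$. Hence $\delta=0$ and $\kappa=0$. Thus $Y$ has a dual on one side, and the braiding provides a dual on the other side.

Finally, $c^2$ has finite order and $\lambda$ is a unit. Hence $(c^2)^\lambda$ is the identity on $X\otimes Y$ if and only if $c^2$ is, and non-degeneracy is inherited from $\Cen$.
\end{proof}

\begin{Lemma}\label{lem:simple}
With their original multiplications and units, $A_\pm$ are simple commutative algebras in $\Cen^\sigma$. The $(A_-,A_+)$-bimodule $A_-\otimes A_+$ in $\Cen^\sigma$ is simple.
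\end{Lemma}

\begin{proof}
Let $A=A_\pm$. By commutativity in $\Cen$, the triple product $A^{\otimes3}\to A$ is unchanged by composition with $c_{12}^2$ and with $c_{23}^2$. It is then also unchanged by $\phi(c_{12}^2,c_{23}^2)$, which lies in the finite group that they generate. So $A$ is associative in $\Cen^\sigma$. In the same way, $m\circ c\circ(c^2)^\mu=m$. The notion of an ideal does not involve the associator, so $A$ remains simple.

The object $A_+$ is projective by Lemma~\ref{lem:Apm}. By Lemmas~\ref{lem:rigid} and~\ref{lem:separable}, it is a separable algebra in $\Cen^\sigma$. By Lemma~\ref{lem:bimodules}, the category of $(A_-,A_+)$-bimodules in $\Cen^\sigma$ is semisimple. The free bimodule $A_-\otimes A_+$ has the endomorphism space $\omega(I)$, which is one-dimensional by Lemma~\ref{lem:u}. It is therefore simple.
\end{proof}

In the next two lemmas, all structure maps are those of $\Cen^\sigma$, and we write $\tilde c$ for its braiding. In string diagrams, $\tilde c_{X,Y}$ is drawn with $X$ passing over $Y$. For $s\in\omega(X)$ and $t\in\omega(Y)$ we define an element of $\omega(X\otimes Y)$ by
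\begin{equation}\label{eq:J}
J(s\otimes t):=(m_-\otimes\id_{X\otimes Y}\otimes m_+)\circ(\id_{A_-}\otimes\tilde c_{X,A_-}\otimes\id)\circ(\id_{A_-\otimes X}\otimes t\otimes\id_{A_+})\circ s ,
\end{equation}
where $m_\pm$ is the multiplication of $A_\pm$. We identify $\omega(I)$ with $k$ by means of the units of $A_\pm$.

\begin{Lemma}\label{lem:fiber}
The maps $J\colon\omega(X)\otimes\omega(Y)\to\omega(X\otimes Y)$ make $\omega$ a monoidal functor from $\Cen^\sigma$ to vector spaces.
\end{Lemma}

\begin{proof}
Put $B=A_-\otimes A_+$. The space $\omega(Y)$ is the space of bimodule maps $B\to A_-\otimes Y\otimes A_+$. Since $B$ is simple, the evaluation map
\begin{equation}\label{eq:eval}
B\otimes_k\omega(Y)\longrightarrow A_-\otimes Y\otimes A_+
\end{equation}
is injective. By Lemma~\ref{lem:u} both sides have the same dimension, so it is an isomorphism.

The category $\Cen^\sigma$ acts on bimodules by $X\triangleright N=X\otimes N$, where $A_-$ acts through $\tilde c_{X,A_-}^{-1}$. The braiding $\tilde c_{X,A_-}$ identifies $X\triangleright(A_-\otimes Y\otimes A_+)$ with the free bimodule $A_-\otimes X\otimes Y\otimes A_+$. Applying $X\triangleright{?}$ and then $\Hom(I,?)$ to~\eqref{eq:eval} gives an isomorphism $\omega(X)\otimes\omega(Y)\to\omega(X\otimes Y)$, which is~\eqref{eq:J}. It is associative and unital because $\triangleright$ is an action.
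\end{proof}

\begin{Lemma}\label{lem:loop}
For every object $X$ and every $\psi\in\End_D(X)$, we have in $\Cen^\sigma$
\begin{equation}\label{eq:loop}
\ev\circ\tilde c_{X,X^\vee}\circ(\psi\otimes\id)\circ\coev=\Tr_X\bigl(u^\lambda\circ\psi\bigr)\cdot\id_I .
\end{equation}
\end{Lemma}

\begin{proof}
Let $J^-$ be defined as in~\eqref{eq:J}, with $\tilde c_{X,A_-}$ replaced by $\tilde c_{A_-,X}^{-1}$. We claim that for $t\in\omega(X)$ and $s\in\omega(Y)$,
\begin{equation}\label{eq:swap}
\omega(\tilde c_{X,Y})\,J(t\otimes s)=J^-(s\otimes t).
\end{equation}
In the diagrams of both sides, every crossing consists of a strand of $t$ passing over a strand of $s$. The coupons $s$ and $t$ have no incoming strands. By naturality of the braiding, such a diagram therefore depends only on the final order of its six strands. On both sides, $Y$ ends to the left of $X$. The two orders differ only within the pair of $A_-$-strands and within the pair of $A_+$-strands, and each pair is then multiplied. Since $A_\pm$ are commutative, \eqref{eq:swap} follows.

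Now let $Y=X^\vee$ and consider the pairing $\langle s,t\rangle:=\omega(\ev)J(s\otimes t)$. Naturality of the braiding gives two identities of maps $X^\vee\otimes A_-\otimes X\to A_-$:
\begin{align*}
(\id\otimes\ev)\circ(\tilde c_{X^\vee,A_-}\otimes\id)&=(\ev\otimes\id)\circ(\id\otimes\tilde c_{X,A_-}^{-1}),\\
(\id\otimes\ev)\circ(\tilde c^{-1}_{A_-,X^\vee}\otimes\id)&=(\ev\otimes\id)\circ(\id\otimes\tilde c_{A_-,X}).
\end{align*}
The first map occurs in $\omega(\ev)J(s\otimes t)$, and the second in $\omega(\ev)J^-(s\otimes t)$. They differ by the double braiding $\tilde c_{X,A_-}\tilde c_{A_-,X}=(c_{X,A_-}c_{A_-,X})^\lambda$ applied to the first two strands of $t$. Together with~\eqref{eq:swap}, this shows that
\begin{equation}\label{eq:pairing}
\omega(\ev\circ\tilde c_{X,X^\vee})\,J(t\otimes s)=\langle s,M_X^\lambda\,t\rangle .
\end{equation}

By Lemma~\ref{lem:fiber}, the functor $\omega$ preserves duals. Hence $\omega(\coev)(1)=\sum_iJ(t_i\otimes s_i)$, where $(t_i)$ and $(s_i)$ are dual bases for $\langle\,,\rangle$. By~\eqref{eq:pairing}, the image under $\omega$ of the left hand side of~\eqref{eq:loop} is the scalar
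\[
\sum_i\bigl\langle s_i,M_X^\lambda\,\omega(\psi)\,t_i\bigr\rangle=\Tr_{\omega(X)}\bigl(M_X^\lambda\circ\omega(\psi)\bigr).
\]
This equals $\Tr_X(u^\lambda\circ\psi)$ by Lemma~\ref{lem:u}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
For $X=P$, the left hand side of~\eqref{eq:loop} factors through the projective object $P\otimes P^\vee$. If it were non-zero, then $I$ would be projective. By Proposition~\ref{prop:comonad}, $H$ would then be cosemisimple, contrary to our assumption.
\end{proof}

\section{Semisimple Hopf algebras}\label{sec:Hopf}

We now translate Theorem~\ref{thm:trace} into a statement about the antipode of $H$, and deduce the results announced in the introduction.

\subsection{The lifted trace of the squared antipode}

Let $H$ be a semisimple Hopf algebra of dimension $d$ over $\Fp$, so that $H=\bigoplus_V\End(V)$ with $V$ running over the simple modules. Semisimplicity gives
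\[
\dim\Hom_H(V,V^{\vee\vee})=\dim\Hom_H(V\otimes V^\vee,I)=\dim\Hom_H(I,V\otimes V^\vee)=1 .
\]
Hence $S^2$ preserves each block $\End(V)$ and acts on it as conjugation by some $w_V\in\mathrm{GL}(V)$. For $\lambda\in\Zh$ we obtain
\begin{equation}\label{eq:blocks}
\Tr_H(S^{2\lambda})=\sum_V\Tr_V(w_V^{\lambda})\,\Tr_V(w_V^{-\lambda})=\Tr_H(S^{-2\lambda}),
\end{equation}
where $S^{2\lambda}$ stands for $(S^2)^\lambda$.

Choose $N$ prime to $p$ such that all eigenvalues of all $w_V$ are $N$th roots of unity. Let $\zeta\in\mathbb C$ be a primitive $N$th root of unity, and fix a ring homomorphism $\pi\colon\Z[\zeta]\to\Fp$. It is bijective on $N$th roots of unity. Let $a_V\in\Z[\zeta]$ be the sum of the lifts of the eigenvalues of $w_V$, counted with multiplicities. Following~\cite{EG}, we consider
\begin{equation}
f:=\sum_Va_V\,\overline{a_V}\ \in\ \Z[\zeta].
\end{equation}
This is the sum of the lifts of the eigenvalues of $S^2$. The trivial module contributes $1$, and every conjugate of $a_V$ has absolute value at most $\dim V$. Therefore all Galois conjugates $f'$ of $f$ are real and satisfy
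\begin{equation}\label{eq:bounds}
1\leq f'\leq d .
\end{equation}

\begin{Proposition}\label{prop:divisible}
If $H$ is not cosemisimple, then $\Tr_H(S^{2\lambda})=0$ for all $\lambda\in\Zh^\times$, and $f\in p\,\Z[\zeta]$.
\end{Proposition}

\begin{proof}
We apply Theorem~\ref{thm:trace} to the regular module $P=D$, with $\psi$ the right multiplication by $u^{-\lambda}$. Then $u^\lambda\circ\psi$ is the automorphism $S^{2\lambda}$ of $D$. It preserves the factorization $D=D_-\otimes D_+$, and the antipode of $D_-$ is the transpose of $S^{-1}$. Using~\eqref{eq:blocks}, we find
\[
0=\Tr_D(S^{2\lambda})=\Tr_H(S^{-2\lambda})\,\Tr_H(S^{2\lambda})=\Tr_H(S^{2\lambda})^2 .
\]
This proves the first claim.

Every automorphism $\tau$ of $\Q(\zeta)$ is given by $\zeta\mapsto\zeta^\lambda$ for some $\lambda\in\Zh^\times$. By~\eqref{eq:blocks}, we have $\pi(\tau f)=\Tr_H(S^{2\lambda})=0$. The ideals $\tau^{-1}(\ker\pi)$ exhaust the primes of $\Z[\zeta]$ above $p$, so $f$ lies in all of them. Since $p$ does not divide $N$, it is unramified, and the intersection of these primes is $p\,\Z[\zeta]$.
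\end{proof}

\subsection{Kaplansky's fifth conjecture for $p>\dim H$}

We use the following facts about a finite dimensional Hopf algebra $H$ over an arbitrary field.
\begin{itemize}
\item $H$ is semisimple if and only if it has an integral $\Lambda$ with $\varepsilon(\Lambda)=1$ (Maschke's theorem).
\item $H$ is semisimple and cosemisimple if and only if $\Tr_H(S^2)\neq0$~\cite{LR1}.
\item If $H$ is semisimple and cosemisimple, then $S^2=\id$~\cite[Thm.~3.1]{EG}.
\end{itemize}

\begin{Theorem}\label{thm:main}
Let $H$ be a Hopf algebra of dimension $d$ over a field of characteristic $p>d$. Then the following are equivalent:
\begin{enumerate}
\item $H$ is semisimple.
\item $H$ is cosemisimple.
\item $S^2=\id$.
\end{enumerate}
\end{Theorem}

\begin{proof}
If (3) holds, then $\Tr_H(S^2)=d\neq0$, which gives (1) and (2). Conversely, (1) and (2) together give (3). By duality, it remains to show that (1) implies (2).

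Suppose that $H$ is semisimple but not cosemisimple. Then $H$ has an integral $\Lambda$ with $\varepsilon(\Lambda)=1$, and $\Tr_H(S^2)=0$. Both properties persist under field extensions, so we may assume that the ground field contains $\Fp$. Choose a basis of $H$. The structure constants of $H$ and the coordinates of $\Lambda$ generate a finitely generated $\Fp$-algebra. Reducing modulo a maximal ideal of this algebra gives a Hopf algebra of dimension $d$ over $\Fp$ with the same two properties. We may therefore assume that $H$ is defined over $\Fp$.

By Proposition~\ref{prop:divisible} and~\eqref{eq:bounds}, the number $f/p$ is a non-zero algebraic integer whose conjugates all lie in the interval $(0,d/p\,]$. Its norm is at least $1$. Hence $p\leq d$, which is a contradiction.
\end{proof}

\begin{Example}
Let $H$ be the algebra of functions on $\Z/p$ with values in $\Fp$. It is semisimple, and its dual $\Fp[\Z/p]$ is not. Here $f=d=p$. Thus the equivalence of (1) and (2) in Theorem~\ref{thm:main} fails for $p=d$, for every prime $p$.
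\end{Example}

\begin{Remark}
The assumption $p>d$ entered only in the proof of Theorem~\ref{thm:main}. Proposition~\ref{prop:divisible} holds in every positive characteristic. Since semisimple and cosemisimple Hopf algebras satisfy $S^2=\id$, it applies to any counterexample to Kaplansky's conjecture over $\Fp$. It does not decide whether a semisimple Hopf algebra is cosemisimple under the weaker assumption that $p$ does not divide $d$.
\end{Remark}

\subsection{Ocneanu rigidity}

In positive characteristic, Ocneanu rigidity is known for fusion categories of non-zero global dimension~\cite[Sec.~9]{ENO}. The finiteness and lifting theorems for Hopf algebras likewise assume cosemisimplicity in addition to semisimplicity. Theorem~\ref{thm:main} removes this extra assumption for $p>d$.

\begin{Cor}
Let $k$ be an algebraically closed field of characteristic $p>d$.
\begin{enumerate}
\item For every semisimple Hopf algebra $H$ of dimension $d$ over $k$, we have
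\[
H^n_{DY}(\Hmod,X,Y)=0\qquad\text{for all }n>0\text{ and all }X,Y\in\Cen(\Hmod).
\]
\item There are only finitely many semisimple Hopf algebras of dimension $d$ over $k$, up to isomorphism.
\item Each of them lifts to a Hopf algebra over the ring of Witt vectors $W(k)$, uniquely up to isomorphism.
\end{enumerate}
\end{Cor}

\begin{proof}
By Theorem~\ref{thm:main}, these Hopf algebras are cosemisimple. The first statement then follows from Proposition~\ref{prop:comonad}. For semisimple and cosemisimple Hopf algebras, the second statement is \c{S}tefan's theorem~\cite{St}, and the third is~\cite[Thm.~2.1]{EG}.
\end{proof}

\begin{thebibliography}{GHS}

\bibitem[CST]{CST} K.~Coulembier, M.~Stroi\'nski, D.~Tubbenhauer, \emph{Simple algebras and exact module categories}, arXiv:2501.06629.

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and a group closely connected with $\mathrm{Gal}(\overline\Q/\Q)$}, Leningrad Math.\ J.\ 2 (1991), 829--860.

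\bibitem[EG]{EG} P.~Etingof, S.~Gelaki, \emph{On finite-dimensional semisimple and cosemisimple Hopf algebras in positive characteristic}, Int.\ Math.\ Res.\ Not.\ 1998, no.~16, 851--864.

\bibitem[EK]{EK} P.~Etingof, D.~Kazhdan, \emph{Quantization of Lie bialgebras, I}, Selecta Math.\ 2 (1996), 1--41.

\bibitem[ENO]{ENO} P.~Etingof, D.~Nikshych, V.~Ostrik, \emph{On fusion categories}, Ann.\ of Math.\ 162 (2005), 581--642.

\bibitem[EO]{EO} P.~Etingof, V.~Ostrik, \emph{Finite tensor categories}, Mosc.\ Math.\ J.\ 4 (2004), 627--654.

\bibitem[EP]{EP} P.~Etingof, D.~Penneys, \emph{Rigidity of non-negligible objects of moderate growth in semisimple braided categories}, preprint (2024).

\bibitem[GHS]{GHS} A.~M.~Gainutdinov, J.~Haferkamp, C.~Schweigert, \emph{Davydov-Yetter cohomology, comonads and Ocneanu rigidity}, arXiv:1910.06094.

\bibitem[Ih]{Ih} Y.~Ihara, \emph{On the embedding of $\mathrm{Gal}(\overline\Q/\Q)$ into $\widehat{GT}$}, in: The Grothendieck theory of dessins d'enfants, London Math.\ Soc.\ Lecture Note Ser.\ 200 (1994), 289--321.

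\bibitem[Ka]{Ka} I.~Kaplansky, \emph{Bialgebras}, Lecture notes, University of Chicago, 1975.

\bibitem[LR1]{LR1} R.~Larson, D.~Radford, \emph{Finite dimensional cosemisimple Hopf algebras in characteristic 0 are semisimple}, J.~Algebra 117 (1988), 267--289.

\bibitem[LR2]{LR2} R.~Larson, D.~Radford, \emph{Semisimple cosemisimple Hopf algebras}, Amer.\ J.\ Math.\ 110 (1988), 187--195.

\bibitem[Mc]{Mc} R.~McRae, \emph{Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras}, arXiv:2611.17732.

\bibitem[Ra]{Ra} D.~Radford, \emph{Minimal quasitriangular Hopf algebras}, J.~Algebra 157 (1993), 285--315.

\bibitem[Sc]{Sc} P.~Schauenburg, \emph{The monoidal center construction and bimodules}, J.~Pure Appl.\ Algebra 158 (2001), 325--346.

\bibitem[Se]{Se} P.~\v{S}evera, \emph{Quantization of Lie bialgebras revisited}, Selecta Math.\ 22 (2016), 1563--1581.

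\bibitem[Sh]{Sh} K.~Shimizu, \emph{Non-degeneracy conditions for braided finite tensor categories}, Adv.\ Math.\ 355 (2019), 106778.

\bibitem[So]{So} Y.~Sommerh\"auser, \emph{On Kaplansky's fifth conjecture}, J.~Algebra 204 (1998), 202--224.

\bibitem[St]{St} D.~\c{S}tefan, \emph{The set of types of $n$-dimensional semisimple and cosemisimple Hopf algebras is finite}, J.~Algebra 193 (1997), 571--580.

\end{thebibliography}

\end{document}
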